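\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\begin{document}

\title[Inhomogeneous Landau--Coulomb diffusion]{Global solutions to the spatially inhomogeneous Landau--Coulomb diffusion with a quadratic source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the kinetic equation
\[
\partial_tf+v\cdot\nabla_xf=A[f]:D_v^2f+\alpha f^2,\qquad (x,v)\in\T^3\times\R^3,
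\]
where $A[f]$ is the Landau--Coulomb diffusion matrix, has global smooth solutions for $0\le\alpha\le1/2$. The initial datum is any Schwartz function lying above a Gaussian; no smallness or symmetry is required. The case $\alpha=1$ is the Landau equation. For it we prove that finiteness of one weighted $L^{25/3}_{t,x,v}$ norm rules out both blow-up and the formation of vacuum, with no hypothesis on the solution that is pointwise in $x$. Both results rest on a Hardy inequality for the kinetic operator which assumes no uniform upper or lower bound on $A[f]$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns the equation
\begin{equation}\label{eq:main}
\partial_tf+v\cdot\nabla_xf=A[f]:D_v^2f+\alpha f^2,\qquad f(0)=f_0,
\end{equation}
for $f(t,x,v)\ge0$, with $x\in\T^3=\R^3/\mathbb Z^3$, $v\in\R^3$ and $0\le\alpha\le1$. The diffusion matrix and its trace are
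\[
A[f](v)=\frac1{8\pi}\int_{\R^3}\frac{\Pi(v-w)}{|v-w|}f(w)\,dw,\qquad
a[f]=\operatorname{tr}A[f]=(-\triangle_v)^{-1}f,
\]
where $\Pi(z)$ is the orthogonal projection onto $z^\perp$. Solutions obey the mass balance
\begin{equation}\label{eq:mass}
\int f(t)\,dxdv+(1-\alpha)\int_0^t\!\!\int f^2\,dxdvds=\int f_0\,dxdv.
\end{equation}

For $\alpha=1$, \eqref{eq:main} is the Landau equation with Coulomb potential. Its resemblance to $u_t=\triangle u+u^2$ raises the question of whether the non-local diffusion can hold the quadratic term in check \cite{Vil}. The parameter $\alpha$ measures this competition while leaving the scalings of the equation intact. Krieger and Strain \cite{KS} introduced it in the model $u_t=a[u]\triangle u+\alpha u^2$, which has no transport term and isotropic diffusion. They obtained global radial non-increasing solutions for $\alpha<1/2$, and by a finer argument for $\alpha<2/3$. Gressman, Krieger and Strain \cite{GKS} reached $\alpha<74/75$, and Gualdani and Guillen \cite{GG} reached $\alpha=1$. Guillen and Silvestre \cite{GS} then proved that the spatially homogeneous Landau equation does not blow up, by showing that the Fisher information decreases. Bowman and Ji \cite{BJ} did the same for the isotropic model.

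Transport destroys the monotonicity of the Fisher information, and much less is known once $f$ depends on $x$. Global smooth solutions exist near Maxwellians \cite{Guo}. For large data there are conditional results. These assume bounds on the hydrodynamic densities and on some $L^p_v$ norm \cite{GIMV,HS,HST,SS}, or, most recently, only that $f\in L^1_tL^\infty_{x,v}$ \cite{GHS}. All of these hypotheses are uniform in $x$. Unconditional results are known for several related equations. In the toy model of \cite{IM} and in the Landau--Fermi--Dirac equation \cite{GH}, a maximum principle bounds $f$ from the outset. In the fuzzy Landau equation \cite{GGPTZ}, collisions are averaged in $x$. On the other side, the inhomogeneous Landau equation with very hard potentials does form singularities \cite{BCGJVY}.

In \eqref{eq:main} the collisions are local in $x$, and for $\alpha>0$ the maximum principle gives only $\frac d{dt}\|f\|_\infty\le\alpha\|f\|_\infty^2$. We know of no earlier large data global result for \eqref{eq:main} with any $\alpha>0$. Let $\cS$ be the space of smooth functions on $\T^3\times\R^3$ all of whose derivatives decay faster than any power of $|v|$. We consider data with
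\begin{equation}\label{eq:data}
f_0\in\cS,\qquad f_0(x,v)\ge c_0e^{-\beta_0|v|^2}\quad\text{for some }c_0,\beta_0>0.
\end{equation}

\begin{theorem}\label{thm:global}
Let $0\le\alpha\le\frac12$ and let $f_0$ satisfy \eqref{eq:data}. Then \eqref{eq:main} has a unique non-negative solution $f\in C^1([0,\infty);\cS)$. It is strictly positive, and
\[
\lim_{t\to\infty}\|f(t)\|_{L^r(\T^3\times\R^3)}=0,\qquad 1<r<22/3.
\]
\end{theorem}

Thus the range of $\alpha$ in the first theorem of \cite{KS} survives when one restores the transport term and the true anisotropic matrix, and drops radial symmetry and monotonicity. Most of the proof applies to the Landau equation itself. Write $\jap v=\sqrt{1+|v|^2}$.

\begin{theorem}\label{thm:cont}
Let $0\le\alpha\le1$, let $f_0$ satisfy \eqref{eq:data}, and let $f\in C^1([0,T);\cS)$ be a non-negative solution of \eqref{eq:main} with $T<\infty$. Suppose that
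\begin{equation}\label{eq:crit}
\int_0^T\!\!\int_{\T^3\times\R^3}f^{25/3}\jap v^{k_0}\,dxdvdt<\infty,\qquad k_0=2000.
\end{equation}
Then $f$ extends as a strictly positive solution in $\cS$ beyond the time $T$.
\end{theorem}

\begin{remark}
By interpolation, \eqref{eq:crit} holds if $f\in L^9_{t,x,v}$ and one sufficiently high total moment $\int f\jap v^k\,dxdv$ stays bounded. Free transport leaves the integrals of $f^9$ and $f\jap v^k$ unchanged, unlike the hydrodynamic bounds above. We have made no attempt to lower $k_0$.
\end{remark}

We do not settle global regularity for the Landau equation: the range $\frac12<\alpha\le1$ is left open. The restriction enters only through the decay of $\|f\|_{L^p_{x,v}}$, which the inequality of \cite{GKS} provides when
\[
\alpha<\frac1p+\frac{4(p-1)}{(p+1)^2}.
\]
We need $p=22/3$. The scaling of the Kolmogorov equation suggests that any $p>6$ should suffice, which would give $\alpha<169/294$. Reaching $\alpha=1$ would require a different a priori bound.

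The difficulty in using an $L^p_{x,v}$ bound is that it controls $A[f]$ neither from above nor from below at any given point $(t,x)$. The estimates for kinetic equations in \cite{GIMV} therefore do not apply. Our substitute is Lemma~\ref{lem:key}, which expresses the following dichotomy. Where a level set is narrow in $v$, it carries Dirichlet energy. Where it is wide in $v$, it disperses in $x$, and Serre's compensated integrability \cite{Serre} quantifies this using only $L^1$ bounds on the equation. Moreover, the Coulomb matrix cannot be very degenerate at points where it is large. Together these facts give a Hardy inequality in which the potential is $a[f]$ itself. It plays a role like that of the $\eps$-Poincar\'e inequality of \cite{GG2} in the homogeneous theory. We use it three times: to exclude vacuum, to close a De Giorgi iteration, and to control large velocities.

Throughout we fix
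\[
p=\frac{22}3,\qquad q=p+1=\frac{25}3,\qquad\kappa=2-\frac3q=\frac{41}{25}.
\]
The symbols $\nabla$ and $D^2$ refer to $v$, and $A=A[f]$, $a=a[f]$. The notation $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means that both $X\lesssim Y$ and $Y\lesssim X$. A single integral sign with no domain or variable is taken over $\T^3\times\R^3$. A double one is taken over $[0,T']\times\T^3\times\R^3$, or over the indicated subset, where $T'<T$ is arbitrary. Constants are independent of $T'$ unless marked otherwise.

Section~\ref{sec:local} contains the local theory and Section~\ref{sec:hardy} the Hardy inequality. Theorem~\ref{thm:cont} is proved in Section~\ref{sec:cont}, and Theorem~\ref{thm:global} in Section~\ref{sec:global}.

\section{Local existence theory}\label{sec:local}

The arguments of this section are standard for $\alpha=1$; see \cite{CSS,HS,HST}. We give them in order to cover all $\alpha$.

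\begin{prop}\label{prop:local}
Let $0\le\alpha\le1$ and let $f_0$ satisfy \eqref{eq:data}. There is a unique non-negative solution $f\in C^1([0,T_{\max});\cS)$ on a maximal interval. For $T'<T_{\max}$ it satisfies
\begin{equation}\label{eq:floor}
f\ge c_{T'}e^{-\beta_0|v|^2}\quad\text{on }[0,T'].
\end{equation}
Suppose that $T\le T_{\max}$ is finite, and that on $[0,T)$, for some $\delta>0$,
\begin{equation}\label{eq:twosided}
f\le C_m\jap v^{-m}\ \text{ for every }m,\qquad f\ge\delta\ \text{ for }|v|\le\tfrac12.
\end{equation}
Then $T<T_{\max}$.
\end{prop}

\subsection{Basic identities}
Set
\[
\cP u=\partial_tu+v\cdot\nabla_xu-A:D^2u,\qquad\Gamma(u)=A\nabla u\cdot\nabla u,
\]
so that $\cP f=\alpha f^2$. For $\Theta:\R\to\R$ and $\varphi=\varphi(v)$ we have
\begin{equation}\label{eq:chain}
\begin{split}
\cP\,\Theta(u)&=\Theta'(u)\cP u-\Theta''(u)\Gamma(u),\\
\cP(u\varphi)&=\varphi\cP u-uA:D^2\varphi-2A\nabla u\cdot\nabla\varphi.
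\end{split}
\end{equation}
Since $\Pi(z)/|z|=D^2|z|$, we have $\operatorname{div}A=\nabla a$ and $\sum\partial_i\partial_jA_{ij}=-f$. Hence, for $u$ decaying rapidly in $v$,
\begin{equation}\label{eq:basic}
\int_{\R^3}A:D^2u\,dv=-\int_{\R^3}fu\,dv,\qquad\frac d{dt}\int u+\int fu=\int\cP u.
\end{equation}
For a unit vector $e$,
\begin{equation}\label{eq:line}
A[\varphi](v)e\cdot e=\frac1{8\pi}\int_{\R^3}\frac{\operatorname{dist}(w,v+\R e)^2}{|v-w|^3}\varphi(w)\,dw.
\end{equation}

\subsection{Construction by iteration}
Let $\|f\|_{m,k}^2=\sum_{|\gamma|\le m}\|\jap v^k\partial^\gamma_{x,v}f\|_{L^2}^2$. Given $0\le g\in C([0,T'];\cS)$, consider the linear problem
\[
\partial_tf+v\cdot\nabla_xf=A[g]:D^2f+\alpha gf,\qquad f(0)=f_0.
\]
We claim that for $m\ge10$ and $k\ge2$,
\begin{equation}\label{eq:tame}
\frac d{dt}\|f\|_{m,k}\lesssim\big(1+\|g\|_{m-1,2}\big)\|f\|_{m,k}+\|g\|_{m,2}\|f\|_{m-1,k}.
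\end{equation}
Apply $\partial^\gamma$ and pair with $\omega\partial^\gamma f$, where $\omega=\jap v^{2k}$. The terms with at most one derivative on $A[g]$ are handled by
\begin{align*}
\int\omega\,h\,A[g]:D^2h&\le\frac12\int\partial_i\partial_j\big(\omega A_{ij}[g]\big)h^2,\\
\int\omega A'_{ij}\,\partial_i\partial_jh\,\partial h&=\frac12\int\partial(\omega A'_{ij})\,\partial_ih\,\partial_jh-\int\partial_j(\omega A'_{ij})\,\partial_ih\,\partial h.
\end{align*}
Here $\partial$ is a first order derivative, $A'=\partial A[g]$, and repeated indices are summed. In all other terms each factor carries at most $m$ derivatives. For these we use $\sup_v|A[\varphi]|\lesssim\|\jap v^2\varphi\|_{L^2_v}$ and apply the Sobolev embedding to the factor of lower order. This proves \eqref{eq:tame}.

The linear problem is solved by vanishing viscosity, and its solution is non-negative by the maximum principle. Iterate the map $g\mapsto f$. By \eqref{eq:tame}, the iterates are bounded in $\|\cdot\|_{10,2}$ on a time interval depending only on $\|f_0\|_{10,2}$. By induction on $m$, they are bounded in every $\|\cdot\|_{m,k}$ on the same interval. The energy estimate for differences gives convergence, and uniqueness, in $\|\cdot\|_{0,2}$.

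On $[0,T']$ the function $a$ is bounded, so $\cP(e^{-Ct-\beta_0|v|^2})\le0$ for $C$ large. As $\cP f\ge0$, the maximum principle yields \eqref{eq:floor}.

\subsection{Bounds for the derivatives}
Assume \eqref{eq:twosided}. By \eqref{eq:line},
\[
Ae\cdot e\approx\jap v^{-3}(1+|v\times e|^2)=:A_0(v)e\cdot e\quad(|e|=1),\qquad|\nabla a|\lesssim\jap v^{-2}.
\]
Near a point $(t_0,x_0,v_0)$ with $t_0\ge T/2$, follow \cite{CSS} and use the coordinates $(t_0+t,\,x_0+Sx+tv_0,\,v_0+Sv)$, where $S=A_0(v_0)^{1/2}$. On a backward cylinder of fixed size, $\cP$ becomes a kinetic operator with a uniformly elliptic matrix. In divergence form it has a bounded drift. Two interior estimates hold for such operators. A H\"older norm of $u$ is bounded by $\|u\|_\infty+\|\cP u\|_\infty$ \cite{GIMV}. If the matrix is H\"older continuous, then a H\"older norm of $D^2u$ is bounded by those of $u$ and $\cP u$, with a constant polynomial in the H\"older norm of the matrix \cite[Section 2]{HS}.

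Call $u$ \emph{rapidly decaying} if $\jap v^mu$ is bounded on $[0,T)\times\T^3\times\R^3$ for every $m$. Write $u\in\cH$ if these functions are also uniformly H\"older continuous, with some exponent. Undoing the change of coordinates costs only a power of $\jap{v_0}$. For $u\in C^1([0,T);\cS)$ we therefore have:
\begin{itemize}
\item[(H)] if $u$ and $\cP u$ are rapidly decaying, then $u\in\cH$;
\item[(S)] if $f,u,\cP u\in\cH$, then $D^2u\in\cH$.
\end{itemize}
In particular $f,D^2f\in\cH$. Suppose that $\partial^\gamma f,D^2\partial^\gamma f\in\cH$ for $|\gamma|<m$. For $|\gamma|=m$,
\[
\cP\partial^\gamma f=\sum_{0\ne\gamma'\le\gamma}\binom\gamma{\gamma'}A[\partial^{\gamma'}f]:D^2\partial^{\gamma-\gamma'}f+\alpha\,\partial^\gamma(f^2)-[\partial^\gamma,v\cdot\nabla_x]f.
\]
For $k>2$, the right side multiplied by $\jap v^k$ is at most $C(1+\sum_{|\gamma|=m}\|\jap v^k\partial^\gamma f\|_\infty)$. The maximum principle and Gronwall's inequality show that $\partial^\gamma f$ is rapidly decaying. Then (H) gives $\partial^\gamma f\in\cH$, and (S) gives $D^2\partial^\gamma f\in\cH$. Hence $\|f(t)\|_{10,2}$ stays bounded on $[0,T)$, and the solution continues. This proves Proposition~\ref{prop:local}.

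\section{A Hardy inequality for the kinetic operator}\label{sec:hardy}

Let $B\subset\R^3$ be a ball of radius $R$, and let $2B$, $3B$ be its concentric dilates. For a smooth function $u(t,x,v)$ with $0\le u\le1$, define
\[
N_B(u)=\int_{v\in3B}u(0)+\iint_{v\in3B}\Big[|\cP u|+\Gamma(u)+\Big(1+f+\frac a{R^2}\Big)\one_{u>0}\Big].
\]
The implicit constants in this section are absolute.

\subsection{Dispersion of wide level sets}
We use the following case of \cite[Theorem 2.3]{Serre}. Let $\mathbb M$ be a bounded, compactly supported field of symmetric non-negative $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\begin{equation}\label{eq:serre}
\int_{\R^4}(\det\mathbb M)^{1/3}\lesssim\big(|\operatorname{Div}\mathbb M|(\R^4)\big)^{4/3}.
\end{equation}
As in \cite{Serre}, we apply it to a matrix of velocity moments.

\begin{lemma}\label{lem:disp}
For $u$ and $B$ as above,
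\[
\int_0^{T'}\!\!\int_{\T^3}\Big(\int_{2B}u\,dv\Big)^2dxdt\lesssim(R+R^2)\,N_B(u)^{4/3}.
\]
\end{lemma}

\begin{proof}
After a Galilean change of variables, $B$ is centered at $0$. Put $N=N_B(u)$. Let $U=u\,\psi(v/R)$, where $0\le\psi\le1$ is smooth, equals $1$ for $|v|\le2$, and vanishes for $|v|\ge3$. With $\xi=(1,v/R)\in\R^4$, set
\[
\rho=\int_{\R^3}U\,dv,\qquad\mathbb M=\int_{\R^3}U\,\xi\otimes\xi\,dv.
\]
In the variables $(t,y)$, where $y=x/R$, the first identity in \eqref{eq:basic} applied to $\xi U$ gives
\[
\operatorname{Div}\mathbb M=\int_{\R^3}\xi\,(\partial_t+v\cdot\nabla_x)U\,dv=\int_{\R^3}\big[\xi(\cP U-fU)-2A\nabla U\cdot\nabla\xi\big]dv.
\]
Since $\nabla u=0$ where $u=0$, we have $R^{-1}|A\nabla u|\le\Gamma(u)+aR^{-2}\one_{u>0}$. Using \eqref{eq:chain} and \eqref{eq:basic}, we obtain
\[
\int_0^{T'}\!\!\int_{\T^3}\big(|\operatorname{Div}\mathbb M|+|\mathbb M|\big)dxdt+\sup_{t\le T'}\int_{\T^3}|\mathbb M|\,dx\lesssim N.
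\]
Let $L=1+R$, and let $\chi\ge0$ be a cutoff equal to $1$ on $[-1,1]^3$. Then $|\nabla_y[\chi(x/L)]|\lesssim1$. So the divergence of $\one_{[0,T']}(t)\chi(x/L)\mathbb M$, viewed on $\R^4_{t,y}$, has total mass $\lesssim(L/R)^3N$.

Where $\rho>0$ we have $\det\mathbb M=\rho^4\det\mathbb V$, where $\mathbb V$ is the covariance matrix of $v/R$ under $U\,dv/\rho$. By Chebyshev's inequality, half of the mass of $U$ lies in an ellipsoid of volume $CR^3(\det\mathbb V)^{1/2}$. As $U\le1$, this volume is at least $\rho/2$. Therefore $(\det\mathbb M)^{1/3}\gtrsim\rho^2/R^2$, and \eqref{eq:serre} yields
\[
(L/R)^3R^{-2}\int_0^{T'}\!\!\int_{\T^3}\rho^2\,dxdt\lesssim(L/R)^4N^{4/3}.\qedhere
\]
\end{proof}

\subsection{The decomposition}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $\Omega\subset\{u=1,\ v\in B,\ t\le T'\}$ be measurable. Let $r:\Omega\to(0,R]$ and $\lambda:\Omega\to(0,\infty)$ be measurable functions such that
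\[
A(t,x,v')\ge\lambda(t,x,v)\,\mathrm{Id}\qquad\text{whenever }|v'-v|\le r(t,x,v).
\]
Then $\Omega=\Omega_1\cup\Omega_2$, where
\[
\iint_{\Omega_1}\frac\lambda{r^2}\lesssim N_B(u),\qquad\iint_{\Omega_2}r^3\lesssim(R+R^2)N_B(u)^{4/3}.
\]
\end{lemma}

\begin{proof}
Let $\rho=\int_{2B}u\,dv$, and let $\Omega_2$ be the part of $\Omega$ where $r^3\le\rho$. The $v$-section of $\Omega$ has measure at most $\rho$, so the second bound follows from Lemma~\ref{lem:disp}.

At a point of $\Omega_1=\Omega\setminus\Omega_2$ we have $u(v)=1$, while the mean of $u$ over $B_r(v)\subset2B$ is less than $\frac12$. Hence
\[
1\lesssim\int_{B_r(v)}\frac{|\nabla u(v')|}{|v-v'|^2}\,dv'\lesssim\frac r{\sqrt\lambda}\,\mathcal M\big(\one_{2B}\Gamma(u)^{1/2}\big)(v),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator in $v$. The first bound follows because $\mathcal M$ is bounded on $L^2$.
\end{proof}

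Fix from now on a smooth non-decreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{prop}[Hardy inequality]\label{prop:hardy}
Let $W>0$ and $0<\sigma\le R$ be measurable functions on a set $Z\subset[0,T']\times\T^3\times B$. Assume that at each point of $Z$,
\begin{equation}\label{eq:nondeg}
A(t,x,v')\ge W\sigma^2\,\mathrm{Id}\qquad\text{for }|v'-v|\le\sigma,
\end{equation}
and that
\[
\cK:=(R+R^2)^3\iint_ZW^4\sigma^{-9}\le1.
\]
Then
\begin{equation}\label{eq:hardyu}
\iint_{Z\cap\{u=1\}}W\lesssim\cK^{2/17}N_B(u).
\end{equation}
Moreover, for every smooth $g\ge0$,
\begin{equation}\label{eq:hardyg}
\iint_ZWg^2\lesssim\cK^{2/17}\bigg(\int_{v\in3B}g(0)^2+\iint_{v\in3B}\Big[g|\cP g|+\Gamma(g)+\Big(1+f+\frac a{R^2}\Big)g^2\Big]\bigg).
\end{equation}
\end{prop}

\begin{proof}
We may assume $\cK>0$. Put $\eta=\cK^{2/17}$ and apply Lemma~\ref{lem:key} with $\lambda=W\sigma^2$ and $r=\sqrt\eta\,\sigma$. Then $\iint_{\Omega_1}W\lesssim\eta N_B(u)$. By H\"older's inequality,
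\[
\iint_{\Omega_2}W\le\Big(\iint_ZW^4r^{-9}\Big)^{1/4}\Big(\iint_{\Omega_2}r^3\Big)^{3/4}\lesssim\eta^{-9/8}\cK^{1/4}N_B(u)=\eta N_B(u).
\]
This is \eqref{eq:hardyu}. Apply it to $u_j=\zeta(2^{1-j}g-1)$, $j\in\mathbb Z$, multiply by $4^j$, and sum. We obtain \eqref{eq:hardyg}, because
\begin{gather*}
g^2\approx\sum_j4^j\one_{u_j=1}\approx\sum_j4^j\one_{u_j>0},\\
4^j\big(|\cP u_j|+\Gamma(u_j)\big)\lesssim\big(g|\cP g|+\Gamma(g)\big)\one_{2^{j-1}\le g\le2^j}.\qedhere
\end{gather*}
\end{proof}

\subsection{Controlling the elliptic operator where it is large}
A function in $L^q$ cannot concentrate along a line. This is how we verify \eqref{eq:nondeg}.

\begin{lemma}\label{lem:tube}
Let $\varphi\ge0$ be supported in $B_L(v)$, with $\|\varphi\|_{L^q(\R^3)}\le F$ and $b:=a[\varphi](v)>0$. Then $b\lesssim FL^\kappa$. Moreover, if $s=c(b/F)^{1/\kappa}$ with a small absolute constant $c$, then
\[
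A[\varphi](v')\gtrsim b\,s^2L^{-2}\,\mathrm{Id}\qquad\text{for }|v'-v|\le s.
\]
\end{lemma}

\begin{proof}
The conjugate exponent $q'$ lies in $(1,3)$ and satisfies $3/q'-1=\kappa$. The first claim is H\"older's inequality. Fix a unit vector $e$, and consider the tube of radius $2s$ around $v+\R e$. By H\"older's inequality it contributes at most $CFs^\kappa\le b/2$ to $a[\varphi](v)$. If $w\in B_L(v)$ is outside the tube, then $\operatorname{dist}(w,v'+\R e)\ge s$ and $|v'-w|\le\frac32|v-w|$. So the kernel in \eqref{eq:line}, evaluated at $v'$, is $\gtrsim s^2L^{-2}|v-w|^{-1}$.
\end{proof}

\begin{cor}\label{cor:tube}
Let $F_*(t,x)=\|\jap v^{20}f(t,x,\cdot)\|_{L^q(\R^3)}$. Then $a\lesssim F_*/\jap v$. Condition \eqref{eq:nondeg} holds everywhere with
\[
W=a,\qquad\sigma=c\jap v^{-1}(a/F_*)^{2/3}\le1,
\]
and for this choice
\begin{equation}\label{eq:K}
W^4\sigma^{-9}\lesssim F_*^q\,a^{-13/3}\jap v^{20/3}.
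\end{equation}
\end{cor}

\begin{proof}
H\"older's inequality gives $a\lesssim F_*/\jap v$ and $a[\jap\cdot^{18}f]\lesssim F_*$. Put $\theta=a(v)/F_*\lesssim1$. By the second bound, the velocities $|w|\ge C\theta^{-1/18}$ contribute at most half of $a(v)$. Apply Lemma~\ref{lem:tube} to the remaining part of $f$, with $L\lesssim\jap v\theta^{-1/18}$ and $s\approx\theta^{25/41}$. Since $\frac{25}{41}+\frac1{18}<\frac23$, this gives \eqref{eq:nondeg}. Finally $W^4\sigma^{-9}\approx a^{-2}F_*^6\jap v^9$, and $F_*^6\lesssim F_*^q(a\jap v)^{-7/3}$.
\end{proof}

\section{The continuation criterion}\label{sec:cont}

In this section $f$ satisfies the hypotheses of Theorem~\ref{thm:cont}. Constants may depend on $f_0$, on $T$, and on the integral \eqref{eq:crit}. That integral bounds $F_*$ in $L^q_{t,x}$. Since $a\lesssim F_*/\jap v$ and $q>3$, it also bounds $f+a$ in $L^q_{t,x,v}$.

\subsection{Controlling the elliptic operator from below}

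\begin{prop}\label{prop:negative}
For every $m\ge1$ we have $\displaystyle\sup_{t<T}\int_{|v|\le2}f^{-2m}<\infty$.
\end{prop}

\begin{proof}
Let $\beta(t)=3\beta_0e^{4t}$ and $g=\big(e^{-\beta(t)\jap v^2}/f\big)^m$. By \eqref{eq:floor}, $g^2$ and its first two derivatives have Gaussian decay on $[0,T']$, which justifies the integrations below. From \eqref{eq:chain},
\[
\cP\log g=m\big(2\beta a-4\beta\jap v^2-\alpha f-\Gamma(\log f)\big).
\]
Therefore
\[
g\cP g=2m\beta\,ag^2-G,\qquad\text{where }G\ge4m\beta\jap v^2g^2,
\]
and \eqref{eq:basic} gives
\begin{equation}\label{eq:negenergy}
\frac d{dt}\int g^2+\int\big(fg^2+2\Gamma(g)+2G\big)=4m\beta\int ag^2.
\end{equation}
For $\Lambda\ge1$ let $Z=\{a\ge\max(\Lambda,\jap v^2)\}$, and put
\[
X=\iint_Zag^2,\qquad H=\int g(0)^2+\Lambda\iint g^2.
\]
We have $a\le\jap v^2+\Lambda+a\one_Z$. The contribution of $\jap v^2$ to the right side of \eqref{eq:negenergy} is absorbed by $G$. Thus, with a constant independent of $\Lambda$,
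\[
\int g(T')^2+\iint\big[g|\cP g|+\Gamma(g)+(1+f+a)g^2\big]\lesssim H+X.
\]
On $Z$, the right side of \eqref{eq:K} is at most $F_*^q/\Lambda$. Cover $\R^3$ by unit balls whose triples have bounded overlap. On each of them $\cK\lesssim\Lambda^{-1}$. Summing \eqref{eq:hardyg}, we get $X\lesssim\Lambda^{-2/17}(H+X)$ for large $\Lambda$. Fix $\Lambda$ so large that $X\le H$. Then $\int g(T')^2\lesssim H$ for all $T'<T$, and Gronwall's inequality finishes the proof.
\end{proof}

Define $\nu(t,x)=\big(\int_{|v|\le1}f^{-1}dv\big)^{-1}$. By Markov's inequality, $f\ge\nu$ on a subset of the unit ball of measure at least $3$. A tube of small fixed radius covers at most half of this subset. So \eqref{eq:line}, Proposition~\ref{prop:negative} and Jensen's inequality give
\begin{equation}\label{eq:nu}
A\gtrsim\nu\jap v^{-3}\,\mathrm{Id},\qquad\nu^{-1}\in L^m((0,T)\times\T^3)\quad\text{for all }m<\infty.
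\end{equation}

\subsection{The De Giorgi iteration}
One statement yields both the upper and the lower bound for $f$.

\begin{prop}\label{prop:DG}
There is $\mu_*>0$, independent of $T'$, with the following property. Let $h$ be a smooth function on $[0,T']\times\T^3\times\R^3$, with $h(0)\le1$ and with $\{h>1\}$ bounded. Suppose that
\begin{gather*}
\cP h=\alpha fh+\Sigma,\qquad|\Sigma|\le3(f+a)\quad\text{on }\{h>1\},\\
|\{h>1\}|\le\mu_*,\qquad|\{h>1,\ |v|>V\}|\le V^{-k_0}\quad\text{for all }V\ge2.
\end{gather*}
Then $h\le2$.
\end{prop}

\begin{proof}
Let $\eps=10^{-3}$. Take levels $1\le\ell<\ell+3d\le2$ and set $\mu=|\{h>\ell\}|\le\mu_*$. We claim that
\begin{equation}\label{eq:gain}
|\{h>\ell+3d\}|\lesssim d^{-3}\mu^{1+\eps}.
\end{equation}
Granting this, the measures $\mu_j=|\{h>2-2^{-j}\}|$ satisfy $\mu_{j+1}\lesssim8^j\mu_j^{1+\eps}$. They tend to zero if $\mu_*$ is small, which proves the proposition. To prove \eqref{eq:gain} we may assume $\mu>0$. Put
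\[
n=\mu^{1-1/q}=\mu^{22/25},\qquad V=\mu^{-\eps}.
\]

\emph{Step 1: the energy estimate.} Let $\Theta$ be smooth and vanish on $(-\infty,\ell]$, with $0\le\Theta''\le1$, $\Theta''=1$ on $[\ell+d,2]$, and $\Theta''=0$ on $[3,\infty)$. Then $0\le\Theta'\le2$ and $h\Theta'(h)-\Theta(h)\le4$. By \eqref{eq:chain} and \eqref{eq:basic},
\[
\frac d{dt}\int\Theta(h)+\int\Theta''(h)\Gamma(h)=\int f\big(\alpha h\Theta'(h)-\Theta(h)\big)+\int\Theta'(h)\Sigma.
\]
Since $\alpha\le1$, H\"older's inequality gives
\[
\iint_{\ell+d\le h\le2}\Gamma(h)\lesssim\iint_{h>\ell}(f+a)\lesssim n.
\]
For $i=1,2$ let $u_i=\zeta((h-\ell-id)/d)$. Then $u_i(0)=0$, and
\begin{equation}\label{eq:ui}
\iint\big[|\cP u_i|+\Gamma(u_i)+(1+f+a)\one_{u_i>0}\big]\lesssim d^{-2}n.
\end{equation}
Note that $u_1=1$ where $u_2>0$, and that $u_2=1$ where $h>\ell+3d$.

\emph{Step 2: a better bound for $a$.} Let $\Lambda=\mu^{-2/25}$. On the set $\{a\ge\Lambda\jap v^2\}$, the right side of \eqref{eq:K} is at most $F_*^q\Lambda^{-13/3}$. So on every unit ball $\cK^{2/17}\lesssim\Lambda^{-26/51}\le\Lambda^{-1/2}$. Apply \eqref{eq:hardyu} to $u_1$ and sum over a cover by unit balls. This gives
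\[
\iint_{u_2>0,\ |v|\le V+4}a\lesssim\Lambda V^2\mu+\Lambda^{-1/2}d^{-2}n\lesssim R^2d^{-2}n,\qquad R:=V\mu^{1/50}\le1.
\]
Now cover $\{|v|\le V\}$ by balls $B$ of this smaller radius $R$, whose triples have bounded overlap and lie in $\{|v|\le V+4\}$. By the last estimate and \eqref{eq:ui},
\[
\sum_BN_B(u_2)\lesssim d^{-2}n.
\]

\emph{Step 3: the gain.} Let $\Omega=\{u_2=1,\ |v|\le V,\ \nu\ge\mu^\eps\}$. By \eqref{eq:nu}, Lemma~\ref{lem:key} applies to $u_2$ on each of these balls, with
\[
\lambda=c\mu^{4\eps},\qquad r=\mu^{\frac3{50}+\frac52\eps}\le R.
\]
Summing over the balls, and using $\sum N_B^{4/3}\le(\sum N_B)^{4/3}$, we find
\[
|\Omega|\lesssim\frac{r^2}\lambda\,d^{-2}n+\frac R{r^3}\,(d^{-2}n)^{4/3}\lesssim d^{-3}\Big(\mu^{1+\eps}+\mu^{\frac{76}{75}-\frac{17}2\eps}\Big)\lesssim d^{-3}\mu^{1+\eps}.
\]
It remains to bound the rest of $\{u_2=1\}$. The part with $|v|>V$ has measure at most $V^{-k_0}=\mu^2$. By \eqref{eq:nu}, the part with $|v|\le V$ and $\nu<\mu^\eps$ has measure $\lesssim V^3\mu^{m\eps}$, which equals $\mu^2$ for $m=2003$. This proves \eqref{eq:gain}.
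\end{proof}

\subsection{Pointwise bounds}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
We verify \eqref{eq:twosided}.

\emph{Upper bound.} Take $h=f/M$, so that $\Sigma=0$. By \eqref{eq:crit} and Chebyshev's inequality, Proposition~\ref{prop:DG} applies when $M$ is large, independently of $T'$. Hence $f\le2M$ on $[0,T)$.

\emph{Lower bound.} Take $h=3-|v|^2-f/\delta$. On $\{h>1\}$ we have $|v|^2<2$ and $f<2\delta$, and
\[
\Sigma=2a-\alpha(3-|v|^2)f.
\]
If $\delta$ is small, then $h(0)\le1$ by \eqref{eq:data}, and $|\{h>1\}|\le\mu_*$ by Proposition~\ref{prop:negative}. Hence $f\ge\delta(1-|v|^2)$ on $[0,T)$.

\emph{Decay in $v$.} We use the barrier argument of \cite{GHS}. Fix $m>2$ and let $\Phi=Ke^{\Lambda t}\jap v^{-m}$, with $K$ so large that $\Phi(0)>f_0$. Since $\Pi(v-w)v=\Pi(v-w)w$,
\[
\Pi(v-w):D^2\Phi=\frac{m\Phi}{\jap v^2}\Big((m+2)\frac{|\Pi(v-w)v|^2}{\jap v^2}-2\Big)\le0\qquad\text{if }|w|^2\le\frac{2\jap v^2}{m+2}.
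\]
Suppose that $f$ touches $\Phi$ from below at a first time $t<T$. At the contact point $\Phi=f\le2M$, and
\[
\Lambda\Phi\le A:D^2\Phi+\alpha f^2\lesssim\frac\Phi{\jap v^2}\int_{|w|\gtrsim\jap v}\frac{\Phi(w)}{|v-w|}\,dw+\Phi^2\lesssim\Phi^2\lesssim M\Phi,
\]
with constants depending only on $m$. This is impossible for large $\Lambda$. Hence $f\le\Phi$ on $[0,T)$, and Proposition~\ref{prop:local} completes the proof.
\end{proof}

\section{Global existence theory}\label{sec:global}

It remains to establish \eqref{eq:crit} for $\alpha\le\frac12$. We need the inequality of \cite{GKS}, in a form that allows weights:
\begin{equation}\label{eq:GKS}
\int_{\R^3}\phi^2\,dv\le\int_{\R^3}\frac{\Gamma(\phi)}f\,dv
\end{equation}
for smooth, rapidly decaying $\phi$. The proof is the one given there. With $\mathsf k(z)=\Pi(z)/(8\pi|z|)$, two integrations by parts give
\[
\int_{\R^3}\phi^2\,dv=\int_{\R^6}\mathsf k(v-w)\nabla\phi(v)\cdot\nabla\phi(w)\,dvdw.
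\]
Since $\mathsf k$ is even and non-negative, the Cauchy--Schwarz inequality with the weights $f(w)/f(v)$ and $f(v)/f(w)$ yields \eqref{eq:GKS}.

\begin{prop}\label{prop:weights}
Let $0\le\alpha\le\frac12$, and let $T\le T_{\max}$ be finite. Then for every $k\ge0$,
\[
\int_0^T\!\!\int f^q\jap v^k\,dt<\infty.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the energy inequality.} Let $\omega=\jap v^{k/2}$ and $g=f^{p/2}\omega$, and set
\[
D=\int\omega^2\Gamma(f^{p/2}),\qquad I=\int fg^2=\int f^q\jap v^k,\qquad Y=\int\frac a{\jap v^2}\,g^2.
\]
We have $\cP(f^p)=p\alpha f^q-\frac{4(p-1)}p\Gamma(f^{p/2})$. Hence \eqref{eq:chain} and \eqref{eq:basic} give
\[
\frac d{dt}\int g^2\le(p\alpha-1)I-\frac{4(p-1)}pD+C_k\big(\sqrt{DY}+Y\big).
\]
Inequality \eqref{eq:GKS} with $\phi=f^{q/2}\omega$ gives
\[
\sqrt I\le\frac qp\sqrt D+C_k\sqrt Y.
\]
In both estimates $C_0=0$. The assumption on $\alpha$ is used here:
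\[
(p\alpha-1)\frac{q^2}{p^2}\le\frac83\cdot\frac{625}{484}=\frac{1250}{363}<\frac{1254}{363}=\frac{4(p-1)}p.
\]
By Young's inequality, there is an absolute $c>0$ such that
\begin{equation}\label{eq:energy}
\frac d{dt}\int g^2+c(D+I)\le C_kY,\qquad C_0=0.
\end{equation}
Taking $k=0$, we see that $\|f(t)\|_{L^p}$ is non-increasing, and that $F(t,x):=\|f(t,x,\cdot)\|_{L^q(\R^3)}$ belongs to $L^q((0,T)\times\T^3)$.

From now on we may assume $k\ge25$. For $K\ge4$ write $a=b+b'$, where $b$ is the contribution of the velocities $w$ with $|w-v|\le K\jap v$.

\emph{Step 2: distant velocities.} Let $F_j(t,x)$ be the $L^q_v$ norm of $f\jap v^{k/q}$ on the shell $S_j=\{2^j\le\jap v<2^{j+1}\}$. H\"older's inequality gives
\[
\sup_{S_i}b'\lesssim\sum_{2^j\gtrsim K2^i}2^{-j(k/q-\kappa)}F_j,\qquad\int_{S_i}\frac{g^2}{\jap v^2}\,dv\lesssim2^{i(k/q-\kappa)}F_i^p.
\]
Since $k/q-\kappa\ge1$ and $F_i^pF_j\le F_i^q+F_j^q$, it follows that
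\begin{equation}\label{eq:far}
\int\frac{b'}{\jap v^2}\,g^2\le C_kK^{-1}I.
\end{equation}

\emph{Step 3: comparable velocities.} Let $W=b/\jap v^2$. By Lemma~\ref{lem:tube} with $L=K\jap v$, and because $\kappa<2$, we have $W\le C_KF$. By the same lemma, \eqref{eq:nondeg} holds with
\[
\sigma=c_K\jap v(W/F)^{1/\kappa}.
\]
Cover $\R^3$ by balls $B_R(v_0)$ with $R=\jap{v_0}/10$, whose triples have bounded overlap. On each triple $\jap v\approx R$, and $\sigma\le R$ if $c_K$ is small. Take $Z=\{W\ge\Lambda,\ v\in B_R(v_0)\}$. Since $9/\kappa<q$ and $F/W\ge1/C_K$, on $Z$ we have
\[
W^4\sigma^{-9}\le C_KR^{-9}W^4(F/W)^q\le C_KR^{-9}\Lambda^{-13/3}F^q.
\]
The factor $R^{-9}$ cancels against $(R+R^2)^3\lesssim R^6$ and the volume of the ball. Thus $\cK\le C_K\Lambda^{-13/3}\|F\|_{L^q}^q$, uniformly over the cover. Only the unweighted norm from Step~1 appears here.

By \eqref{eq:chain}, $\int[g|\cP g|+\Gamma(g)]\lesssim D+I+Y$. Summing \eqref{eq:hardyg} over the cover and adding \eqref{eq:far}, we get, for large $\Lambda$,
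\[
\int_0^{T'}Y\,dt\le C_{K,\Lambda}\Big(\int g(0)^2+\iint g^2\Big)+\Big(\frac{C_k}K+\frac{C_{K}}{\sqrt\Lambda}\Big)\int_0^{T'}(D+I+Y)\,dt.
\]
Choose first $K$ and then $\Lambda$ large, and insert this in \eqref{eq:energy}. The result is
\[
\int g(T')^2+\frac c2\int_0^{T'}(D+I)\,dt\lesssim\int g(0)^2+\iint g^2.
\]
Gronwall's inequality bounds the right side uniformly in $T'<T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $f$ be the solution from Proposition~\ref{prop:local}. If $T_{\max}$ were finite, Proposition~\ref{prop:weights} would give \eqref{eq:crit} with $T=T_{\max}$. Theorem~\ref{thm:cont} would then extend $f$ past $T_{\max}$. So $T_{\max}=\infty$, and $f>0$ by \eqref{eq:floor}.

\emph{Large time behavior.} By \eqref{eq:mass}, the function $\|f(t)\|_{L^2}^2$ is integrable on $(0,\infty)$. By \eqref{eq:chain} and \eqref{eq:basic}, its derivative is $\int[(2\alpha-1)f^3-2\Gamma(f)]\le0$. It therefore tends to zero. The $L^1$ and $L^p$ norms are non-increasing, so interpolation gives decay in $L^r$ for all $1<r<p$.
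\end{proof}

\end{document}
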